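\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\JB}[1]{\langle #1\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\kk}{\mathfrak k}
\newcommand{\CK}{\mathbf{CK}}
\newcommand{\eps}{\epsilon}
\newcommand{\les}{\lesssim}
\newcommand{\supp}{\operatorname{supp}}

\title[Inviscid damping for the generalized SQG equation]{Asymptotic stability of the Couette flow for the generalized SQG equation in a finite channel}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study the inviscid generalized surface quasi-geostrophic equation with parameter $0<\alpha<1$ in a periodic channel, near the shear flow generated by a constant scalar. An analysis of G\'omez-Serrano, Ionescu and Jia suggested that a forward cascade rules out inviscid damping for every $\alpha>0$. We prove that damping does occur. Every small Gevrey-$\frac1s$ perturbation with $s>\frac{1+\alpha}2$, supported away from the walls, gives a global smooth solution whose velocity converges to a shear flow. The horizontal component converges at the rate $\JB t^{\alpha-1}$ and the vertical component at the rate $\JB t^{\alpha-2}$. The same holds near the Couette flow on $\T\times\R$. The cascade is stopped by a cancellation between the transport and reaction terms.
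\end{abstract}
\maketitle

\section{Introduction}
We consider the generalized surface quasi-geostrophic (gSQG) equation in the channel $\Omega=\T\times I_*$, $I_*=(0,1)$,
\begin{equation}\label{gsqg}
\partial_t\Theta+\nabla^\perp\Psi\cdot\nabla\Theta=0,\qquad \Psi=-K\Theta,\qquad K=(-\Delta)^{-\gamma/2},\qquad \gamma=2-\alpha .
\end{equation}
Here $\nabla^\perp=(-\partial_y,\partial_x)$ and $\Delta$ is the Dirichlet Laplacian. The case $\alpha=0$ is the Euler equation and the case $\alpha=1$ is the SQG equation. The constant $\Theta\equiv-1$ is a steady state with velocity $(b(y),0)$, where $b=-\partial_yK1$. For $\alpha=0$ this is the Couette flow $b=y-\frac12$. For $0<\alpha<1$ the profile $b$ is analytic with $b'>0$ in $I_*$ (Lemma \ref{green}), and we keep the name. Writing $\Theta=-1+\theta$, we obtain
\begin{equation}\label{main eq}
\begin{cases}
\partial_t\theta+b(y)\partial_x\theta+u\cdot\nabla\theta=0,\\
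u=(u^1,u^2)=\nabla^\perp\psi,\qquad \psi=-K\theta,\\
\theta|_{t=0}=\theta_{\rm in}.
\end{cases}
\end{equation}
We call this \emph{case} (C). We also treat \emph{case} (R), which is \eqref{main eq} with $I_*=\R$ and $b(y)=y$.

\subsection{Main Result}
The subscripts $0$ and $\neq$ denote the average in $x$ and its complement.

\begin{theorem}\label{thm}
Let $0\le\alpha<1$, $\frac{1+\alpha}2<s_0<1$, $\lambda_{\rm in}>0$, and let $N\ge3$ be an integer. Let $I_0,I_1\subset I_*$ be compact intervals, with $I_0$ in the interior of $I_1$. In both cases \textup{(C)} and \textup{(R)} there is $\eps_0>0$ such that, if
\[
\supp\theta_{\rm in}\subset\T\times I_0,\qquad \norm{e^{\lambda_{\rm in}\JB\nabla^{s_0}}\theta_{\rm in}}_{L^2(\T\times\R)}\le\eps\le\eps_0,
\]
then \eqref{main eq} has a unique global smooth solution with the following properties for all $t\ge0$.
\begin{enumerate}
\item \textup{(Compact support)} $\supp\theta(t)\subset\T\times I_1$.
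\item \textup{(Scattering)} There is $\theta_\infty\in H^N$ such that, with $U_\infty=b+\partial_yK(\theta_\infty)_0$,
\begin{equation}\label{scat}
\norm{\theta(t,x+tU_\infty(y),y)-\theta_\infty(x,y)}_{H^N}\les\frac{\eps^2}{\JB t^{1-\alpha}} .
\end{equation}
\item \textup{(Damping)} The velocity satisfies
\begin{equation}\label{damp}
\norm{u^1_{\neq}}_{L^2(\Omega)}\les\frac{\eps}{\JB t^{1-\alpha}},\qquad
\norm{u^2}_{L^2(\Omega)}+\norm{b+u^1_0-U_\infty}_{L^2(I_*)}\les\frac{\eps}{\JB t^{2-\alpha}} .
\end{equation}
\end{enumerate}
\end{theorem}

The following remarks place the theorem in the literature.

\begin{remark}
For $\alpha=0$ nonlinear inviscid damping is known, with stronger conclusions. See Bedrossian and Masmoudi \cite{BM} for case (R), Ionescu and Jia \cite{IJ1} for case (C), \cite{IJ2,MZ} for monotone shear flows, and \cite{HIZ} for vorticity that is flat at the walls.

Ionescu and Jia \cite[Section 3]{IJ3} asked whether this mechanism produces global solutions of \eqref{gsqg} near $\Theta=-1$, at least for small $\alpha>0$. They reported an analysis with G\'omez-Serrano that points to a negative answer. It is cited in \cite{GIP,CFMS} as indicating that, for every $\alpha>0$, a forward cascade causes loss of regularity in finite time. As far as we know, no solution with this behavior has been constructed. Theorem \ref{thm} answers the question positively for all $0<\alpha<1$.
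\end{remark}

\begin{remark}
The construction of nontrivial global solutions for $\alpha>0$ is a well-known problem; see \cite{GIP}. The known smooth examples include rotating and travelling waves \cite{CCG,GS} and solutions asymptotic to an unstable vortex \cite{CFMS}. For patches there are quasi-periodic solutions \cite{HHM,GIP} and dispersive perturbations of a half-plane \cite{CGI}. On the other hand, singularities can form at a boundary \cite{Z}. To our knowledge, Theorem \ref{thm} is the first result on nonlinear inviscid damping for any $\alpha>0$. It applies to a full ball of smooth data. The solutions are typically far from rigid motions: by \eqref{scat}, if $\norm{(\theta_{\rm in})_{\neq}}_{L^2}\gg\eps^2$, then $\norm{\nabla\theta(t)}_{L^2}$ grows linearly in time.
\end{remark}

\begin{remark}
Our starting point is the work of Sinambela, Zhao and Zi \cite{SZZ} on the Stokes-transport equation. They keep the scalar away from the walls, cut off the stream function, and split the Green's function into a convolution and a smooth part. This gives a Fourier kernel that decays away from the diagonal, to which resonant multipliers in the style of \cite{BM,MSZ} can be applied. We carry this scheme over to the fractional Biot--Savart law. The additional fact we need is that the Fourier kernel is \emph{even to leading order}; see \eqref{K2}.
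\end{remark}

\begin{remark}
The proof uses $\alpha<1$ throughout, so it does not cover the SQG equation. We do not claim that the exponent $\frac{1+\alpha}2$ is optimal. Scattering is proved in a Sobolev space of any prescribed order, but not in a Gevrey space.
\end{remark}

\subsection{Notations}
The equation is autonomous, so \emph{from now on the initial time is $t=1$}. Fix $s\in(\frac{1+\alpha}2,s_0)$ and set
\[
\kappa=1-s,\qquad \nu=s-\tfrac{1+\alpha}2,\qquad \beta=\tfrac{1+\gamma}2,\qquad \delta=\tfrac{\nu}{100},\qquad n=N+\lceil\tfrac{100}\delta\rceil,\qquad\sigma=\lceil\tfrac{12n}\delta\rceil .
\]
Then $1<\beta\le\frac32$ and
\begin{equation}\label{exponents}
\beta=1+\kappa+\nu,\qquad \gamma=\beta+\kappa+\nu=1+2\kappa+2\nu,\qquad 2s\ge1+2\nu .
\end{equation}
Frequencies are written $p=(p_1,p_2)=(k,\eta)\in\mathbb Z\times\R$, and $\JB p=(1+|p|^2)^{1/2}$. The Fourier transform is normalized so that products become convolutions. Integrals in $p$ include the sum in $k$. We put $p^\perp=(-p_2,p_1)$ and $p_t=(k,\eta-kt)$. For $t\ge1$,
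\begin{equation}\label{elem}
\JB p\le2t\JB{p_t},\qquad\text{and}\qquad t\le2\JB p\JB{p_t}\quad\text{if }p_1\ne0 .
\end{equation}
With a small $\lambda>0$ that is fixed in Section \ref{sec-stream}, let
\[
G(p)=\exp(\lambda t^{-\delta}\JB p^s),\qquad \norm f_m=\norm{\JB p^mG\hat f}_{L^2},\qquad L=t^{\delta/s}.
\]
We have $G(p+q)\le G(p)G(q)$, $G(p)\les1$ for $|p|\le3L$, and $\norm{\JB p^mG\hat f}_{L^1}\les\norm f_{m+2}$. The operator $S_t$ is the sharp Fourier cutoff to vertical frequencies of size at most $t^\delta$. Implicit constants may depend on the fixed parameters, but not on $t$, $\eps$ or the bootstrap constant $\eps_1$.

\subsection{Plan of the paper}
Section \ref{sec-idea} explains the cancellation and defines the coordinates and multipliers. Section \ref{sec-energy} sets up the bootstrap and deduces Theorem \ref{thm} from four propositions. Sections \ref{sec-mult} and \ref{sec-stream} contain the estimates on the multipliers and on the stream function. Sections \ref{sec-nl} and \ref{sec-lin} bound the terms in the energy identity. The kernel is analyzed in Appendix \ref{appA}, and the local theory is in Appendix \ref{appB}.

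\section{Ideas of the proof}\label{sec-idea}
Take $b=y$ and ignore the walls and the mean flow for the moment. The profile $f(t,z,y)=\theta(t,z+ty,y)$ then has the stream function $-|p_t|^{-\gamma}\hat f(p)$. If $f$ stays smooth, the nonzero modes of the stream function decay like $t^{-\gamma}$. This is integrable exactly when $\alpha<1$. The decay fails near the critical time $t=\eta/k$, where we call the frequency $p$ \emph{resonant}.

\subsection{Nonlinear interactions and growth mechanisms}
This subsection is only motivation. A high frequency $q$ and a low frequency $r$ feed $p=q+r$ with the coefficient
\[
(q^\perp\cdot r)\big(|q_t|^{-\gamma}-|r_t|^{-\gamma}\big).
\]
The first part is the reaction term and the second is the transport term. Suppose that $|q|\approx t$, $r_1\neq0$ and $\hat f(r)=O(\eps)$. If $q$ is resonant, with $|q_t|=d\ll t$, the coupling has size $\eps td^{-\gamma}$. If instead $p$ is resonant, with $|p_t|=d$, each of the two parts has size $\eps t^{1-\gamma}$. For $d=1$ the product of these couplings is $\eps^2t^\alpha$, which is unbounded when $\alpha>0$. An echo could then excite another echo with a slightly later critical time, and so on. This count suggests a forward cascade.

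When $p$ is resonant, however, $q_t=-r_t+O(d)$ and the symbol is even. The two parts cancel up to $O(\eps dt^{-\gamma})$. This is the commutator structure that is used to define weak solutions of SQG-type equations \cite{R,CCCGW}. The correct toy model is therefore
\[
\partial_tf_{\rm NR}\approx\eps td^{-\gamma}f_{\rm R},\qquad \partial_tf_{\rm R}\approx\eps dt^{-\gamma}f_{\rm NR}.
\]
If we multiply $f_{\rm R}$ by $(t/d)^\beta$, both coefficients become $\eps(td)^{-(1-\alpha)/2}$. The weight $G$ gives a damping rate $t^{s-1-\delta}$ at frequency $t$. This rate is the larger one when $s>\frac{1+\alpha}2$ and $\delta$ is small.

\subsection{Change of coordinates}
Fix a compact interval $I_2\subset I_*$ with $I_1$ in its interior. Fix Gevrey-$\frac1{s_0}$ cutoffs $\chi_*(y)$ and $\chi(v)$ as follows. The function $\chi_*$ equals $1$ on $I_2$ and is compactly supported in $I_*$. The function $\chi$ equals $1$ near $b(I_1)$ and is supported in the interior of $b(I_2)$.

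We use the coordinates of \cite{BM}, but we build them from a \emph{smoothed} mean flow:
\[
\bar u=S_t(\chi_*u^1_0),\qquad V(t,y)=b(y)+\frac1t\int_1^t\bar u(\tau,y)\,d\tau,\qquad v=V(t,y),\qquad z=x-tv .
\]
Because of the smoothing, the coefficients below are concentrated at frequencies where $G\les1$. Put $\cV_m=1+\norm{V-b}_{H^m(\R)}$.

Under the bootstrap hypotheses below, $V(t,\cdot)$ is a diffeomorphism on $I_2$, $\supp\chi\subset V(t,I_2)$, and $\chi=1$ near $V(t,I_1)$. Let $Y$ be its inverse, and let $a=\partial_yV\circ Y$. Set $f(t,z,v)=\theta(t,x,y)$, extended by zero, and $\phi(t,z,v)=\psi(t,x,y)$. Since $\partial_t(tV)=b+\bar u$, equation \eqref{main eq} becomes
\begin{equation}\label{eq f}
\partial_tf+X\cdot\nabla f=0\quad\text{on }\T\times\R,\qquad X=\cT f+\chi\,(-\bar u\circ Y,\ V_t\circ Y),\qquad \cT f=\chi a\nabla^\perp\phi .
\end{equation}
Here $V_t=\partial_tV$. We regard $\cT$ as a linear operator on all functions of $(z,v)$, by letting $\phi$ be the stream function generated by $\chi f$. We split
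\[
f^\flat=S_tf_0,\qquad f^*=f-f^\flat,\qquad X=\cT f^*+X^\flat,\qquad X^\flat=(h(t,v),g(t,v)),
\]
where
\begin{equation}\label{hg}
g=\chi V_t\circ Y,\qquad h=(\cT f^\flat)^1-\chi\bar u\circ Y=\chi(u_0^1-\bar u)\circ Y-\big(\cT(f_0-f^\flat)\big)^1 .
\end{equation}
On the support of $\widehat{f^*}$, either $q_1\ne0$ or $|q|>t^\delta$. By \eqref{elem},
\begin{equation}\label{star}
\JB{q_t}^{-\gamma}\les t^{-\gamma}\JB q^{2/\delta}\qquad\text{for }q\in\supp\widehat{f^*}.
\end{equation}

\subsection{Key Fourier multipliers}
The weight suggested by the toy model is
\[
w(p)=1+\Big(\frac t{\JB{p_t}}\Big)^\beta .
\]
It increases before each critical time, and we compensate for this with a second weight $J$. Write $\max(|k|,|\eta|)=jt+d$, with an integer $j\ge0$ and $0\le d<t$. Put $J(p)=1$ if $j=0$, and otherwise
\[
\log J(p)=2\beta\Big[\log\Big(1+\frac dj\Big)-\frac dt\log\Big(1+\frac tj\Big)\Big].
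\]
The bracket vanishes at $d=0$ and $d=t$, so $J$ is locally Lipschitz in $(t,\eta)$. The device of using the largest component of the frequency is borrowed from \cite{LMZ,SZZ3}. Finally, let
\[
M(p)=\exp\Big(-\int_1^t|k|\JB{p_\tau}^{-\gamma}d\tau\Big),\qquad A(p)=\JB p^{\sigma+\beta}G(p)w(p)J(p)M(p).
\]
All these weights depend on $t$ and are even in $p$.

\section{Main Energy Estimates}\label{sec-energy}
We define $E(t)=\norm{Af}_{L^2}$ and
\[
\CK_\lambda=\delta\lambda t^{-1-\delta}\norm{\JB\nabla^{s/2}Af}_{L^2}^2,\qquad \CK_M=\int|k|\JB{p_t}^{-\gamma}|A\hat f|^2dp .
\]
Note that $t^{-1-\delta}E^2\les\CK_\lambda$. As in \cite{SZZ3}, the top norm is allowed to grow polynomially. Here the growth rate does not depend on $\sigma$, so the low norms are almost bounded by interpolation.

\subsection{Bootstrap hypotheses}
Let $\eps_1=C_0\eps$, with a large constant $C_0$. We assume that on $[1,T]$:
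\begin{itemize}
\item[\textbf{B1:}] $E(t)\le\eps_1t^3$;
\item[\textbf{B2:}] $\supp\theta(t)\subset\T\times I_1$;
\item[\textbf{B3:}] $\norm{\theta_0(t)}_{H^{10}}\le\eps_1$.
\end{itemize}
By Lemma \ref{local}, $f$ is Gevrey-$\frac1{s_0}$ on compact time intervals, and $E(1)\les\eps$. Since $s<s_0$, the energy $E$ is finite and continuous, and the computations below are justified.

\begin{prop}[Bootstrap]\label{boot}
If $C_0$ is large and $\eps$ is small, then \textup{\textbf{B1}} and \textup{\textbf{B3}} hold on $[1,T]$ with $\eps_1/2$ in place of $\eps_1$. Moreover $\supp\theta(t)$ stays within distance $C\eps_1$ of $\T\times I_0$.
\end{prop}

We apply $A$ to \eqref{eq f} and integrate by parts in the term $X\cdot\nabla Af$. This gives
\begin{equation}\label{identity}
\frac12\frac d{dt}E^2=\JB{(\partial_tA)f,Af}+\frac12\int\operatorname{div}X\,|Af|^2-\mathbf{NL}-\mathbf{MF}-\boldsymbol\Pi,
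\end{equation}
where
\[
\mathbf{NL}=\JB{[A,\cT f^*\cdot\nabla]f^*,Af},\quad \mathbf{MF}=\JB{[A,X^\flat\cdot\nabla]f,Af},\quad\boldsymbol\Pi=\JB{[A,\cT f^*\cdot\nabla]f^\flat,Af}.
\]
The next four propositions hold under \textbf{B1}--\textbf{B3}, for small $\eps_1$.

\begin{prop}[Low norms]\label{low}
We have
\begin{gather}
\norm f_n\les\eps_1t^\delta,\qquad\norm{f_0}_n\les\eps_1,\qquad\norm{\partial_t\theta_0}_{H^{2n}}\les\eps_1^2t^{-\gamma-1+4\delta},\label{low1}\\
\norm{\cT f^*}_n\les\eps_1t^{-\gamma+\delta},\qquad\norm{X^\flat}_n+\norm{V_t}_{H^{2n}}\les\eps_1t^{-2}.\label{low2}
\end{gather}
\end{prop}

\begin{prop}[Transport and reaction]\label{NL}
$|\mathbf{NL}|\les\eps_1\CK_\lambda+\eps_1^2t^2E$.
\end{prop}

\begin{prop}[Mean flow]\label{MF}
$|\mathbf{MF}|\les\eps_1\CK_\lambda+\eps_1^2t^2E$.
\end{prop}

\begin{prop}[Linear term]\label{Pi}
$|\boldsymbol\Pi|\les\eps_1(\CK_\lambda+\CK_M)+\eps_1^2t^2E$.
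\end{prop}

\begin{proof}[Proof of Proposition \ref{boot}]
By \eqref{low2}, the divergence term in \eqref{identity} is $O(\eps_1\CK_\lambda)$. Lemma \ref{dtA} and Propositions \ref{NL}--\ref{Pi} then give
\[
\frac12\frac d{dt}E^2+\frac12\CK_\lambda+\CK_M\le\Big(\frac2t+\frac C{t^2}\Big)E^2+C\eps_1(\CK_\lambda+\CK_M)+C\eps_1^2t^2E .
\]
For small $\eps_1$ we absorb the $\CK$ terms. Gronwall's inequality yields $E(t)\les t^2(\eps+\eps_1^2t)$. Integrating the last bound in \eqref{low1} gives $\norm{\theta_0}_{H^{10}}\les\eps+\eps_1^2$. These estimates improve \textbf{B1} and \textbf{B3}. On $\T\times I_1$ we have $|u^2|=|\partial_z\phi|\les\norm{\cT f^*}_{L^\infty}\les\eps_1t^{-\gamma+\delta}$. This is integrable in time, and $\theta$ is transported, so the claim on the support follows.
\end{proof}

\subsection{Conclusion of proof}
Hypothesis \textbf{B1} bounds $\norm\theta_{H^3}$ on bounded time intervals. By Lemma \ref{local} and continuity, the solution is global and \textbf{B1}--\textbf{B3} hold for all $t\ge1$.

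By \eqref{eq f} and Proposition \ref{low}, $\norm{\partial_tf}_{H^{n-1}}\les\eps^2t^{-\gamma+2\delta}$. Hence $\norm f_{H^{n-1}}\les\eps$ uniformly in time. We insert this bound into \eqref{B}, \eqref{zero} and \eqref{resid}, and use \eqref{unif}. The losses $t^\delta$ disappear, and we get
\[
\norm X_{H^{N+2}}\les\eps t^{-\gamma},\qquad\norm{\partial_tf}_{H^{N+1}}\les\eps^2t^{-\gamma},\qquad\norm{\partial_t\theta_0}_{H^{N+2}}\les\eps^2t^{-\gamma-1}.
\]
So $\theta_0$ converges to a limit $\theta_0^\infty$ at the rate $\eps^2t^{-\gamma}$. Let $U_\infty=b+\partial_yK\theta_0^\infty$. The bound on $b+u^1_0-U_\infty$ in \eqref{damp} follows because $\gamma>1$. In case (R) we also use that $\theta_0-\theta_0^\infty$ has mean zero and fixed compact support.

Put $\Xi=t(U_\infty-V)$. Then $\partial_t\Xi=U_\infty-b-\bar u$ is $O(\eps t^{-\gamma})$ in $H^{N+2}(I_2)$, by \eqref{resid}. The function
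\[
\vartheta(t,x,y):=\theta(t,x+tU_\infty(y),y)=f(t,x+\Xi(t,y),V(t,y))
\]
therefore satisfies $\norm{\partial_t\vartheta}_{H^N}\les\eps^2t^{-\gamma}$. This proves \eqref{scat}. Shifting the initial time back to $0$ only composes $\vartheta$ with a fixed shear.

For $k\ne0$ the $k$-th modes in $x$ satisfy $\theta_k=e^{-iktU_\infty}\vartheta_k$, and $U_\infty'\gtrsim1$ on $I_1$. Two integrations by parts give $|\int\theta_k\varphi\,dy|\les(kt)^{-2}\norm{\vartheta_k}_{H^2}\norm\varphi_{H^2}$. By duality, $\Delta^{-1}\theta_{\neq}$ and $\Delta^{-1}\partial_x\theta$ are $O(\eps t^{-2})$ in $L^2$. Also $\theta$ and $\partial_x\theta$ are $O(\eps)$ in $L^2$. Interpolation yields
\[
\norm{u^1_{\neq}}_{L^2}\le\norm{(-\Delta)^{\frac{1-\gamma}2}\theta_{\neq}}_{L^2}\les\eps t^{1-\gamma},\qquad\norm{u^2}_{L^2}=\norm{(-\Delta)^{-\frac\gamma2}\partial_x\theta}_{L^2}\les\eps t^{-\gamma}.
\]
This proves Theorem \ref{thm}. \qed

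\section{Properties of multipliers}\label{sec-mult}

\begin{lemma}\label{dtA}
For almost every $t\ge1$,
\[
\partial_t\log A(p)\le-\frac{\delta\lambda}2t^{-1-\delta}\JB p^s-|k|\JB{p_t}^{-\gamma}+\frac2t+\frac C{t^2}.
\]
\end{lemma}
\begin{proof}
We claim that
\begin{equation}\label{wJ}
\partial_t\log(wJ)\le\frac\beta t+C\min(1,t^{-2s}\JB p^s).
\end{equation}
The lemma follows from this claim. Indeed $2s>1+\delta$, so for large $t$ the last term is at most half of $-\partial_t\log G$. For the remaining times it is at most $Ct^{-2}$.

If $j\ge1$, then $\partial_td=-j$ and $jt+d\le2jt$. Hence
\[
\partial_t\log J\le-\frac{2\beta j}{j+d}+4\beta\,\frac jt\log\Big(1+\frac tj\Big).
\]
The last term is $\les\min(1,(j/t)^s)$, and $j/t\le t^{-2}|p|$. So this term is admissible in \eqref{wJ}. Next,
\[
\partial_t\log w\le\frac\beta t+\beta\,\frac{[k(\eta-kt)]_+}{\JB{p_t}^2}.
\]
The last term vanishes unless $k\eta>0$ and $d':=|\eta|-|k|t>0$. If $d'<t$, then $j=|k|$ and $d=d'$. The term is then at most $\beta jd/(j^2+d^2)\le2\beta j/(j+d)$, which is cancelled by $J$. If $d'\ge t$, it is at most $\beta\min(1,|k|/t)$. This is admissible because $|k|/t\le t^{-2}|p|$.
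\end{proof}

\begin{lemma}\label{ratio}
If $|p-q|\le2|q|$, then
\begin{align}
A(p)&\les\frac{w(p)}{w(q)}\JB{p-q}^6G(p-q)A(q),\label{A1}\\
\JB q\,|A(p)-A(q)|&\les\Big(1+\frac{w(p)}{w(q)}\Big)\JB{p-q}^7G(p-q)\,t^{2\kappa}\JB q^sA(q).\label{A2}
\end{align}
If $p_1=q_1$, then $w(p)\les\JB{p-q}^2w(q)$. Moreover,
\begin{gather}
\JB p^\sigma G(p)\les A(p)\les t^5\JB p^{\sigma+2}G(p),\qquad A(0,\eta)\gtrsim t^\beta\JB\eta^\sigma,\label{A3}\\
\text{for }|p|\le3L:\qquad A(p)\les\JB p^{\sigma+2}\ \text{ if }p_1\ne0,\qquad A(p)\les t^\beta\JB p^\sigma\ \text{ if }p_1=0.\label{A4}
\end{gather}
\end{lemma}
\begin{proof}
By concavity, $0\le\log J\le2\beta\log(1+t/j)$ for $j\ge1$. Thus $1\le J\le(1+t)^3$, and $J-1\les t^2/\JB p$ when $\JB p\gtrsim t^2$.

For fixed $j$, when $d$ is replaced by $d'$, each of the two terms in the bracket defining $J$ changes by at most $\log(1+|d-d'|)$. The bracket is nonnegative and vanishes at the multiples of $t$. Therefore $J(p)\le(1+|p-q|)^6J(q)$ for all $p,q$.

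Since $\gamma>1$, the integral in $M$ is $O(|k|^{1-\gamma})$ for $k\neq0$. It is $O(\JB p^{1-\gamma})$ if $|\eta|\ge2|k|t$. So $M\approx1$ and $1-M\les(t/\JB p)^{\gamma-1}$. By \eqref{elem}, $w-1\les(t^2/\JB p)^\beta$.

These facts give \eqref{A1} and \eqref{A3}. The bound on $w(p)/w(q)$ for $p_1=q_1$ holds because then $p_t-q_t=p-q$. For \eqref{A4}, let $t$ be large and $|p|\le3L$. Then $J(p)=1$, and $|p_t|\ge t/2$ if $p_1\ne0$. For bounded $t$ the claim is trivial.

If $\JB q\le t^2$ or $|p-q|\ge\JB q/4$, then \eqref{A2} follows from \eqref{A1}. Otherwise $\JB p\approx\JB q\ge t^2$. Since $\kappa<\gamma-1$, we have $wJM=1+O((t^2/\JB q)^\kappa)$ at both $p$ and $q$. By the mean value theorem,
\[
\Big|\frac{\JB p^{\sigma+\beta}G(p)}{\JB q^{\sigma+\beta}G(q)}-1\Big|\les|p-q|\JB q^{-\kappa}G(p-q).
\]
This proves \eqref{A2}.
\end{proof}

\section{Stream function estimate}\label{sec-stream}
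The next two lemmas are proved in Appendix \ref{appA}. The first is the analogue of the splitting of the Green's function in \cite{SZZ}. Let
\[
\mathfrak m(\mu)=\frac1{\Gamma(\gamma/2)}\int_0^1\tau^{\frac\gamma2-1}e^{-\tau(\mu_1^2+\mu_2^2)}d\tau .
\]

\begin{lemma}\label{green}
The profile $b$ is analytic and $b'>0$ in $I_*$. On the $k$-th mode, $K$ has the kernel
\[
K_k(y,y')=\frac1{2\pi}\int_\R\mathfrak m(k,\xi)e^{i\xi(y-y')}d\xi+R_k(y,y').
\]
For each compact interval $I\subset I_*$, the $R_k$ are holomorphic and $O(\JB k^{-3})$ on a fixed complex neighborhood of $I\times I$. Consequently, if $\theta$ is supported in $\T\times\supp\chi_*$, then
\begin{equation}\label{order0}
|\widehat{\chi_*u}(k,\eta)|\les\int e^{-c|\eta-\xi|^{s_0}}|\hat\theta(k,\xi)|\,d\xi .
\end{equation}
\end{lemma}

By \eqref{order0} and \textbf{B3}, $\norm{\bar u}_{H^{10}}+\norm{V-b}_{H^{10}}\les\eps_1$. This gives the properties of $V$ stated in Section \ref{sec-idea}.

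We call a function $\mathfrak c(t,\zeta)$ of the vertical frequency \emph{slow} if
\[
|\mathfrak c(t,\zeta)|\les t\exp\big(-c_0(|\zeta|/t^\delta)^s\big).
\]
Here $c_0>0$ is a constant depending only on $\gamma$, $s$, $b$, the intervals and the cutoffs. We now fix $\lambda=c_0/2$. For $|\zeta|>L$ we have $(|\zeta|/t^\delta)^s\ge t^{\delta\kappa}$. Hence every slow function satisfies
\begin{equation}\label{tail}
\norm{\JB\zeta^mG\mathfrak c}_{L^2(|\zeta|>L)}\les_mt^{-20}\qquad\text{for all }m.
\end{equation}

\begin{lemma}\label{kernel}
Assume \textup{\textbf{B2}} and \textup{\textbf{B3}}. There are kernels $\ell^0,\ell^1$ such that, for any function $F$,
\[
\widehat{\cT F}(p)=\int_\R\big[iq^\perp\ell^0(\zeta;q_t)+\ell^1(\zeta;q_t)e_1\big]\hat F(q)\,d\zeta,\qquad q=p-\zeta e_2 .
\]
For $j=0,1$ and $\mu,\mu'\in\mathbb Z\times\R$ they satisfy
\begin{align}
|\ell^j(\zeta;\mu)|&\le\kk(\zeta)\JB\mu^{-\gamma},\label{K1}\\
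|\ell^j(\zeta;\mu)-\ell^j(\zeta;\mu')|&\le\kk(\zeta)\JB{\mu+\mu'}\min(\JB\mu,\JB{\mu'})^{-\gamma-1}.\label{K2}
\end{align}
The majorant $\kk$ is slow, and $\norm\kk_m:=\norm{\JB\zeta^mG\kk}_{L^2}\les_m\cV_{m+10}$ for all integers $m\geq0$. The Fourier transforms of $\eps_1^{-1}\chi\bar u\circ Y$ and $\eps_1^{-1}g$ are slow as well.
\end{lemma}

From now on we write $p=q+r+\zeta e_2$, and $P=\JB{p_t}$, $Q=\JB{q_t}$, $R=\JB{r_t}$. The bilinear expression $\cT F\cdot\nabla F'$ has the symbol
\begin{equation}\label{B}
B(\zeta;q,r)=-(q^\perp\cdot r)\ell^0(\zeta;q_t)+ir_1\ell^1(\zeta;q_t),\qquad|B(\zeta;q,r)|\les\JB q\JB rQ^{-\gamma}\kk(\zeta),
\end{equation}
where $q$ is the frequency of $F$ and $r$ that of $F'$. Its symmetrization $S=B(\zeta;q,r)+B(\zeta;r,q)$ equals
\[
-(q^\perp\cdot r)\big[\ell^0(\zeta;q_t)-\ell^0(\zeta;r_t)\big]+ir_1\big[\ell^1(\zeta;q_t)-\ell^1(\zeta;r_t)\big]+ip_1\ell^1(\zeta;r_t).
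\]
By \eqref{K1} and \eqref{K2}, we obtain the basic cancellation estimate
\begin{equation}\label{null}
|S|\les\kk(\zeta)\Big(\JB q\JB r\JB{q_t+r_t}\min(Q,R)^{-\gamma-1}+|p_1|R^{-\gamma}\Big).
\end{equation}

\begin{lemma}[High norms]\label{high}
Under \textup{\textbf{B1}}--\textup{\textbf{B3}}, the function $\eps_1^{-1}\widehat{X^\flat}$ is slow, and
\begin{gather}
\norm{f_0}_{H^\sigma}+\norm{\theta_0}_{H^\sigma}+t\norm g_{H^\sigma}\les\eps_1t^{3-\beta},\label{high1}\\
\eps_1\norm\kk_{\sigma+2}+\norm{f^\flat}_{H^{\sigma+3}}+\norm{X^\flat}_{H^{\sigma+2}}\les\eps_1t^{3-\beta+12\delta}.\label{high2}
\end{gather}
\end{lemma}
\begin{proof}
The bound on $f_0$ follows from \eqref{A3} and \textbf{B1}. We have $\theta_0=f_0\circ V$, and $\norm{f_0}_{W^{1,\infty}}\les\eps_1$ by \textbf{B3}. So \eqref{tame} and \eqref{order0} give
\[
\norm{\theta_0(t)}_{H^\sigma}\les\eps_1t^{3-\beta}+\eps_1\cV_\sigma\les\eps_1t^{3-\beta}+\eps_1\sup_{\tau\le t}\norm{\theta_0(\tau)}_{H^\sigma}.
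\]
We take the supremum in time and absorb the last term. This bounds $\theta_0$.

The functions $\bar u$, $V-b$ and $f^\flat$ have spectrum in $[-t^\delta,t^\delta]$. Hence
\[
\norm{\bar u}_{H^{\sigma+j}}+\norm{V-b}_{H^{\sigma+j}}+\norm{f^\flat}_{H^{\sigma+j}}\les\eps_1t^{3-\beta+j\delta}\qquad(j\ge0).
\]
This bounds $\kk$ and $f^\flat$. Since $tV_t=\bar u-(V-b)$, it also bounds $g$ and $\chi\bar u\circ Y$, by \eqref{tame}.

Finally, \eqref{K1} gives $|\widehat{\cT f^\flat}|\les\kk*|\widehat{f^\flat}|$. Therefore
\[
\norm{\cT f^\flat}_{H^{\sigma+2}}\les\norm\kk_2\norm{f^\flat}_{H^{\sigma+2}}+\norm\kk_{\sigma+2}\norm{f^\flat}_{H^2}.
\]
Here $\norm\kk_2\les\cV_{12}\les t^{2\delta}$, by \textbf{B3} and the spectral localization. Convolution with $|\widehat{f^\flat}|$ shifts frequencies by at most $t^\delta$, so it preserves slowness. Both claims on $X^\flat$ now follow from \eqref{hg}.
\end{proof}

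\begin{proof}[Proof of Proposition \ref{low}]
The $L^2$ norm of $\theta$ is conserved, so $\norm f_{L^2}\les\eps$. We interpolate with \textbf{B1} and \eqref{high1}, and use $12n/\sigma\le\delta$. This shows that $f$ and $\theta_0$ are $O(\eps_1t^\delta)$ in $H^{4n}$. The frequencies $|p|>L$ contribute at most $L^{4n-\sigma}E\les\eps_1$ to $\norm f_{4n}$. Hence
\begin{equation}\label{almost}
\norm f_{4n}+\norm{\theta_0}_{H^{4n}}\les\eps_1t^\delta,\qquad\cV_{4n}\les t^\delta .
\end{equation}

Averaging \eqref{main eq} in $x$ gives $\partial_t\theta_0=-(\cT f_{\neq}\cdot\nabla f_{\neq})_0\circ V$. The symbol of this quadratic term is $S/2$, restricted to $q_1=-r_1\ne0$. On this set $q_t+r_t=q+r$, so \eqref{null} and \eqref{elem} give
\begin{equation}\label{zero}
|S|\les t^{-\gamma-1}\JB q^5\JB r^5\kk(\zeta).
\end{equation}
Young's inequality, \eqref{almost} and \eqref{tame} now give the bound on $\partial_t\theta_0$. The two factors $f$, the kernel and the composition each cost at most $t^\delta$. Integrating in time, we find
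\begin{equation}\label{unif}
\norm{\theta_0}_{H^{2n}}\les\eps_1,\qquad\cV_{2n}\les1,\qquad\norm\kk_{n+2}\les1 .
\end{equation}
Thus $\norm{f_0}_{H^n}\les\eps_1$. Treating the frequencies $|\eta|>L$ as before, we get $\norm{f_0}_n\les\eps_1$. This proves \eqref{low1}.

By \eqref{K1} and \eqref{star}, $\norm{\cT f^*}_n\les t^{-\gamma}\norm\kk_{n+2}\norm f_{n+1+2/\delta}\les\eps_1t^{-\gamma+\delta}$. At frequencies above $t^\delta$, paying $3/\delta$ derivatives gains a factor $t^{-3}$. So \eqref{almost} gives
\begin{equation}\label{resid}
\norm{\chi_*u^1_0-\bar u}_{H^{2n}}+\norm{\cT(f_0-f^\flat)}_{H^n}\les\eps_1t^{-2}.
\end{equation}
Together with \eqref{low1}, this yields $\norm{\bar u(t)-\bar u(\tau)}_{H^{2n}}\les\eps_1\tau^{-\gamma+4\delta}$ for $\tau\le t$. It follows that
\[
t^2V_t=\bar u(t)+\int_1^t\big(\bar u(t)-\bar u(\tau)\big)d\tau
\]
is $O(\eps_1)$ in $H^{2n}$. By \eqref{hg}, $\norm{X^\flat}_{H^n}\les\eps_1t^{-2}$. By \eqref{tail}, the same bound holds for $\norm{X^\flat}_n$.
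\end{proof}

\section{Estimate of Nonlinear interactions}\label{sec-nl}
One situation occurs in each of the three remaining proofs: $|\zeta|>L$, and $\zeta$ is the largest of the input frequencies. The corresponding contribution is $O(\eps_1^2E)$. Indeed, by \eqref{A3} the weights are at most $Ct^5\JB\zeta^{\sigma+2}$ times the product of the factors $G$ of the inputs. We apply \eqref{tail} to $\kk$ or to $\eps_1^{-1}\widehat{X^\flat}$, and \eqref{low1} to the other factors. We call this the \emph{tail region}.

\subsection{Transport and reaction terms}
We symmetrize in $q$ and $r$. Then the Fourier transform of $[A,\cT f^*\cdot\nabla]f^*$ is the integral over $|r|\le|q|$ of $\widehat{f^*}(q)\widehat{f^*}(r)$ against
\[
\mathcal C-A(r)B(\zeta;q,r),\qquad\text{where}\quad\mathcal C=A(p)S-A(q)B(\zeta;r,q).
\]
The following lemma is the main step of the paper.

\begin{lemma}\label{symbol}
Let $q,r\in\supp\widehat{f^*}$ and $|r|,|\zeta|\le|q|$. Then
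\[
|\mathcal C|\les t^{-1-\nu}\JB q^sA(q)\,(\JB r\JB\zeta)^{n-3}G(r)G(\zeta)\kk(\zeta).
\]
\end{lemma}
\begin{proof}
We write $\les_*$ for inequalities that hold up to a power of $\JB r\JB\zeta$. In each case below the total power is at most $4/\delta+20\le n-3$. We omit the common factor $A(q)G(r)G(\zeta)\kk(\zeta)$. By \eqref{B} and \eqref{star}, $|B(\zeta;r,q)|\les_*\JB qt^{-\gamma}\kk(\zeta)$.

\textbf{Case 1: $|p_t|>t/2$, or $r_1=0$, or $|r|+|\zeta|>t/4$.} Here $w(p)\les_*1$. This is clear in the first alternative. In the other two it follows from $w\le2t^\beta$, since $r_1=0$ forces $|r|>t^\delta$. We write
\[
\mathcal C=A(p)B(\zeta;q,r)+\big(A(p)-A(q)\big)B(\zeta;r,q).
\]
For the reaction part we use \eqref{A1}, $w(q)\ge(t/Q)^\beta$ and $\JB q^\kappa\les(tQ)^\kappa$. By \eqref{exponents}, it is
\[
\les_*\frac{\JB qQ^{-\gamma}}{w(q)}\les\JB q^st^{\kappa-\beta}Q^{\kappa+\beta-\gamma}=\JB q^st^{-1-\nu}Q^{-\nu}.
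\]
By \eqref{A2}, the transport part is $\les_*t^{2\kappa-\gamma}\JB q^s=t^{-1-2\nu}\JB q^s$.

\textbf{Case 2: $|p_t|\le t/2$, $r_1\ne0$ and $|r|+|\zeta|\le t/4$.} Now the output is resonant and the inputs are not, because
\[
|r_t|\ge t-|r|\ge\tfrac34t,\qquad|q_t|\ge|r_t|-|p_t|-|\zeta|\ge\tfrac14t .
\]
From $|p_1|t\le|p|+t/2$ and $p_1\in\mathbb Z$ we get $|p_1|\le2|p|/t\les\JB q/t$. Also $\JB{q_t+r_t}\les\JB\zeta P$. Hence \eqref{null} gives
\[
|S|\les_*\JB qPt^{-\gamma-1}\kk(\zeta).
\]
We have $w(p)\les(t/P)^\beta$, $w(q)\geq1$ and $\JB q\les_*\JB p\les tP$. By \eqref{A1} and \eqref{exponents}, the term $A(p)S$ is
\[
\les_*\JB q^s(tP)^\kappa\Big(\frac tP\Big)^\beta Pt^{-\gamma-1}=\JB q^st^{-1-\nu}P^{-\nu}.
\]
The term $A(q)B(\zeta;r,q)$ does not contain $w(p)$. Since $\JB q\les_*t^2$, it is $\les_*\JB qt^{-\gamma}\les_*t^{-1-2\nu}\JB q^s$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{NL}]
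By \eqref{B} and \eqref{star}, $|A(r)B(\zeta;q,r)|\les t^{-\gamma}\JB q^{2+2/\delta}\kk(\zeta)A(r)$ for $|r|\le|q|$. This term contributes at most $Ct^{-\gamma}\norm f_n\norm\kk_2E^2\les\eps_1\CK_\lambda$.

Consider $\mathcal C$ in the region $|\zeta|\le|q|$. We use Lemma \ref{symbol}, the bound $\JB q^{s/2}\les\JB p^{s/2}(\JB r\JB\zeta)^{s/2}$ and Young's inequality. The contribution is
\[
\les t^{-1-\nu}\norm f_n\norm\kk_n\norm{\JB\nabla^{s/2}Af}_{L^2}^2\les\eps_1\CK_\lambda .
\]

It remains to treat $\mathcal C$ for $|\zeta|>|q|$. Outside the tail region all input frequencies are at most $L$. By \eqref{A4}, \eqref{B} and \eqref{star},
\[
|\mathcal C|\les t^{\beta-\gamma}\JB\zeta^{\sigma+2}\kk(\zeta)(\JB q\JB r)^{1+2/\delta}.
\]
By \eqref{high2}, the contribution is $\les t^{\beta-\gamma}\norm\kk_{\sigma+2}\norm f_n^2E\les\eps_1^2t^{3-\gamma+14\delta}E\le\eps_1^2t^2E$.
\end{proof}

\subsection{Mean flow term}
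\begin{proof}[Proof of Proposition \ref{MF}]
The Fourier transform of $[A,X^\flat\cdot\nabla]f$ is
\[
\int\big(A(p)-A(q)\big)\,iq\cdot\widehat{X^\flat}(\zeta)\,\hat f(q)\,d\zeta,\qquad p=q+\zeta e_2 .
\]
Here $p_1=q_1$, so $w(p)\les\JB\zeta^2w(q)$. By \eqref{A2} and \eqref{low2}, the region $|\zeta|\le|q|$ contributes
\[
\les t^{2\kappa}\norm{X^\flat}_{12}\norm{\JB\nabla^{s/2}Af}_{L^2}^2\les\eps_1\CK_\lambda,
\]
because $2-2\kappa\ge1+2\nu$.

Let $|\zeta|>|q|$. The term with $A(q)$ contributes at most $C\norm{X^\flat}_3E^2\les\eps_1\CK_\lambda$. For the term with $A(p)$ we discard the tail region and use \eqref{A4} and Lemma \ref{high}. The modes $q_1\neq0$ give
\[
\norm{X^\flat}_{H^{\sigma+2}}\norm f_3E\les\eps_1^2t^{3-\beta+13\delta}E\le\eps_1^2t^2E .
\]
When $q_1=0$, only the component $g$ of $X^\flat$ appears. We obtain $t^\beta\norm g_{H^\sigma}\norm{f_0}_3E\les\eps_1^2t^2E$.
\end{proof}

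\section{Estimate of Linear Term}\label{sec-lin}
The term $\boldsymbol\Pi$ is linear in $f^*$, and $f^\flat$ plays the role of a small background profile.

\begin{proof}[Proof of Proposition \ref{Pi}]
First,
\[
|\JB{\cT f^*\cdot\nabla Af^\flat,Af}|\les t^\delta\norm{\cT f^*}_{L^\infty}E^2\les\eps_1\CK_\lambda .
\]
In $A(\cT f^*\cdot\nabla f^\flat)$ we have $r_1=0$ and $|r|\le t^\delta$. Hence $p_1=q_1=k$, and \eqref{B} reduces to
\[
|B(\zeta;q,r)|\le|k|\,|r|\,Q^{-\gamma}\kk(\zeta).
\]
In particular we may assume $k\ne0$.

If $|r|,|\zeta|\le|q|$, then \eqref{A1} gives $A(p)\les\JB{p-q}^8G(p-q)A(q)$. Moreover $Q^{-\gamma}\les\JB{p-q}(PQ)^{-\gamma/2}$. This region contributes at most $C\norm\kk_{12}\norm{f_0}_{12}\CK_M\les\eps_1\CK_M$, by \eqref{unif} and \eqref{low1}.

If $\max(|r|,|\zeta|)>|q|$, then outside the tail region $|p|\le3L$. So $A(p)\les(\JB r+\JB\zeta)^{\sigma+2}$ by \eqref{A4}. By \eqref{high2}, the contribution is
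\[
\les\norm f_2\big(\norm{f^\flat}_{H^{\sigma+3}}\norm\kk_2+\norm{f^\flat}_{H^3}\norm\kk_{\sigma+2}\big)E\les\eps_1^2t^{3-\beta+13\delta}E\le\eps_1^2t^2E .\qedhere
\]
\end{proof}

\appendix
\section{The Fourier kernel of the stream function}\label{appA}

\begin{proof}[Proof of Lemma \ref{green}]
We have $K_k=\Gamma(\gamma/2)^{-1}\int_0^\infty\tau^{\gamma/2-1}e^{-\tau k^2}H_\tau\,d\tau$, where $H_\tau(y,y')$ is the heat kernel of $I_*$. Let $h_\tau(y)=(4\pi\tau)^{-1/2}e^{-y^2/4\tau}$. The term $h_\tau(y-y')$, integrated over $\tau\le1$, gives the part with symbol $\mathfrak m$.

In case (C), $H_\tau(y,y')=\sum_{j\in\mathbb Z}[h_\tau(y-y'+2j)-h_\tau(y+y'+2j)]$. For $\tau\le1$ the remaining images have a sum that is holomorphic and $O(e^{-c/\tau})$ near $I\times I$. They contribute $O(e^{-c'|k|})$. For $\tau\ge1$ the sine expansion shows that $H_\tau$ is entire and locally $O(e^{-\tau})$.

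In case (R), $H_\tau=h_\tau(y-y')$, and the integral over $\tau\ge1$ is entire and locally $O(e^{-k^2/2})$. For $k=0$ we first subtract $h_\tau(0)$ for $\tau\geq1$. This makes the integral converge and changes $\psi$ only by a constant.

Estimate \eqref{order0} follows from $|\mu|\mathfrak m(\mu)\les1$ and from the Gevrey regularity of $\chi_*$ and of $\chi_*(y)R_k(y,y')\chi_*(y')$.

Finally, in case (C) let $H(\tau,y)=\int_0^1H_\tau(y,y')dy'$. This function is strictly decreasing in $\tau$, and
\[
b'=-\partial_y^2K1=-\frac1{\Gamma(\gamma/2)}\int_0^\infty\tau^{-\alpha/2}\partial_\tau H\,d\tau>0 .
\]
The same two expansions show that this integral is holomorphic near $I$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{kernel}]
\textbf{Step 1: the coordinates.} The functions $\bar u$, $V-b$ and $V_t$ have spectrum in $[-t^\delta,t^\delta]$ and are $O(\eps_1)$ in $H^{10}$. So they and their first two derivatives are holomorphic and $O(\eps_1)$ in the strip $|\operatorname{Im}y|\le t^{-\delta}$. If $c$ is small, then on the $ct^{-\delta}$-neighborhood of $I_2$ we have $|\partial_yV|\approx1$ and $|\arg\partial_yV|\le\pi/8$. Hence $V$ is injective on this convex set. Its inverse $Y$ is holomorphic on the $c't^{-\delta}$-neighborhood of the convex hull of $\supp\chi$. Write
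\[
Y(v)-Y(v')=(v-v')D(v,v'),\qquad D(v,v')=\int_0^1Y'\big(v'+\tau(v-v')\big)d\tau .
\]
On this neighborhood, $D$ takes values in a fixed compact subset of the sector $|\arg D|\le\pi/8$.

Suppose that a function is holomorphic and bounded on such a neighborhood, and multiply it by Gevrey cutoffs. By Cauchy's estimates, the derivatives of order $j$ of the product are at most $C(Ct^\delta)^j(j!)^{1/s}$. Its Fourier transform at $\omega$ is therefore $O(\exp(-c(|\omega|/t^\delta)^s))$. This proves the last statement of the lemma.

\textbf{Step 2: the amplitude.} We have $\cT F=\nabla^\perp(\chi a\phi)+(\chi a)'\phi\,e_1$. So it suffices to find the Fourier kernel $\ell[\varrho]$ of the map $F\mapsto\varrho\phi$, for $\varrho\in\{\chi a,(\chi a)'\}$. We can then take
\[
\ell^0=\ell[\chi a],\qquad\ell^1=\ell[(\chi a)']-i\zeta\ell[\chi a].
\]
The substitution $z=x-tv$ only replaces $q$ by $q_t$. We therefore work in the variables $(x,v)$. There the operator has, on the $k$-th mode, the kernel $-\varrho(v)K_k(Y(v),Y(v'))\chi(v')Y'(v')$.

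In the main part of $K_k$ we substitute $\xi\to\xi/D$, which is Kuranishi's classical device. The kernel becomes
\[
\frac1{2\pi}\int\mathfrak a(v,v';k,\xi)e^{i\xi(v-v')}d\xi,\qquad\mathfrak a(v,v';\mu)=-\frac{\varrho(v)\chi(v')Y'(v')}{D}\,\mathfrak m\Big(\mu_1,\frac{\mu_2}D\Big).
\]
Let $\hat{\mathfrak a}$ be the Fourier transform in $(v,v')$. This part of the Fourier kernel is
\begin{equation}\label{lmain}
\ell^{\rm main}(\zeta;\mu)=\int\hat{\mathfrak a}(\zeta-\zeta',\zeta';\mu+\zeta'e_2)\,d\zeta'.
\end{equation}

For $\mu\in\R^2$ and $D$ near the compact set of Step 1, $\operatorname{Re}(\mu_1^2+\mu_2^2/D^2)\gtrsim|\mu|^2$. Hence $\JB\mu^\gamma\mathfrak m(\mu_1,\mu_2/D)$ and $\JB\mu^{\gamma+1}\nabla_\mu[\mathfrak m(\mu_1,\mu_2/D)]$ are holomorphic in $D$ and bounded uniformly in $\mu$. By Lemma \ref{comp}, the functions $\JB\mu^\gamma\mathfrak a$ and $\JB\mu^{\gamma+1}\nabla_\mu\mathfrak a$ are $O(\cV_{m+3})$ in $C^m$. They also satisfy the Gevrey bounds of Step 1. So their Fourier transforms in $(v,v')$ have a common majorant $\mathfrak e(\omega)$, independent of $\mu$, with
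\[
\mathfrak e(\omega)\les_m\cV_{m+3}\JB\omega^{-m}\quad\text{for all }m,\qquad\mathfrak e(\omega)\les\exp\big(-c(|\omega|/t^\delta)^s\big).
\]

\textbf{Step 3: the bounds.} The amplitude is \emph{even} in $\mu$. Therefore
\[
|\hat{\mathfrak a}(\omega;\mu)-\hat{\mathfrak a}(\omega;\mu')|=|\hat{\mathfrak a}(\omega;\mu)-\hat{\mathfrak a}(\omega;-\mu')|\les\mathfrak e(\omega)\,|\mu+\mu'|\min(\JB\mu,\JB{\mu'})^{-\gamma-1}.
\]
This follows from the mean value theorem if $|\mu+\mu'|\le\frac12\min(\JB\mu,\JB{\mu'})$, and from the size bound otherwise. We insert it into \eqref{lmain}. The shift by $\zeta'e_2$ costs at most a factor $C\JB{\zeta'}^4$. So $\ell^{\rm main}$ satisfies \eqref{K1} and \eqref{K2} with the majorant $C\int\JB{\zeta'}^4\mathfrak e(\zeta-\zeta',\zeta')d\zeta'$.

The remainder has the kernel $\mathfrak r_k(v,v')=-\varrho(v)\chi(v')Y'(v')R_k(Y(v),Y(v'))$. As in Step 2, we may assume $|\hat{\mathfrak r}_k|\le\JB k^{-3}\mathfrak e$. Its Fourier kernel is $\ell^{\rm rem}(\zeta;k,\xi)=2\pi\hat{\mathfrak r}_k(\xi+\zeta,-\xi)$. Hence
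\[
|\ell^{\rm rem}(\zeta;\mu)|\les\JB\mu^{-3}\sup_{|\omega|\ge|\zeta|/2}\JB\omega^3\mathfrak e(\omega).
\]
Since $\gamma+1\le3$, this implies both \eqref{K1} and \eqref{K2}.

We take $\kk$ to be $C\JB\zeta$ times the sum of these two majorants. Then $\kk$ is slow for a suitable $c_0$, and $\kk(\zeta)\les_m\cV_{m+9}\JB\zeta^{-m}$. We use the last bound for $|\zeta|\le L$ and \eqref{tail} for $|\zeta|>L$. This gives $\norm\kk_m\les\cV_{m+10}$.
\end{proof}

\section{Auxiliary Estimates}\label{appB}

\begin{lemma}\label{comp}
Assume \textup{\textbf{B3}}. For every integer $m\ge2$ and every $\varphi\in H^m(\R)$,
\begin{equation}\label{tame}
\norm{\varphi\circ V}_{H^m(I_2)}+\norm{\chi\,\varphi\circ Y}_{H^m}\les_m\norm\varphi_{H^m}+\norm\varphi_{W^{1,\infty}}\cV_m .
\end{equation}
Any fixed smooth function of $v$, $v'$, $D(v,v')$, and the values of $Y,Y',Y''$ at $v$ and $v'$, is $O(\cV_{m+3})$ in $C^m$ on $(\supp\chi)^2$.
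\end{lemma}
\begin{proof}
These are the usual Moser estimates. By the chain rule and $Y'=(1/\partial_yV)\circ Y$, a derivative of order $m$ of either composition is a sum of terms $\varphi^{(j)}\prod_lV^{(i_l)}$, up to bounded factors and a change of variable. Here $j,i_l\geq1$ and $(j-1)+\sum_l(i_l-1)=m-1$. The Gagliardo--Nirenberg inequality bounds each term by the right side of \eqref{tame}. The same argument in $L^\infty$, together with $H^{m+3}\subset C^{m+2}$, gives the second claim.
\end{proof}

\begin{lemma}\label{local}
For $\theta_{\rm in}$ as in Theorem \ref{thm}, equation \eqref{main eq} has a unique local smooth solution. It can be continued as long as $\norm\theta_{H^3}$ is bounded and $\supp\theta\subset\T\times I_1$. On each compact interval of existence, $\theta$ is continuous in time with values in a Gevrey-$\frac1{s_0}$ space of positive radius. The same is true of $f$ as long as \textup{\textbf{B2}} and \textup{\textbf{B3}} hold, and $E(1)\les\eps$.
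\end{lemma}
\begin{proof}
Consider $\partial_t\theta+W\cdot\nabla\theta=0$ on $\T\times\R$, with $W=\chi_*\big(be_1-\nabla^\perp K(\chi_*\theta)\big)$. This agrees with \eqref{main eq} while $\supp\theta\subset\T\times I_2$. By \eqref{order0}, for all small $\rho\ge0$,
\[
\norm{e^{\rho\JB\nabla^{s_0}}W}_{H^m}\les1+\norm{e^{\rho\JB\nabla^{s_0}}\theta}_{H^m}.
\]
With $\rho=0$, the classical energy method \cite[Chapter 3]{MB} gives existence, uniqueness and continuation.

For the Gevrey regularity we follow \cite{LO}. Let $Z(p)=\JB p^4e^{\rho(t)\JB p^{s_0}}$. For $|r|\le|q|/2$,
\[
|q|\,|Z(q+r)-Z(q)|\les\JB r(1+\rho\JB q^{s_0})e^{\rho\JB r^{s_0}}Z(q).
\]
For $|r|>|q|/2$ the left side is $\les Z(r)\JB qe^{\rho\JB q^{s_0}}$. Put $\mathcal A=1+\norm\theta_{H^3}+\rho\norm{Z\theta}_{L^2}$. Since $e^x\le e+xe^x$, we have $\norm{e^{\rho\JB\nabla^{s_0}}\theta}_{H^3}\les\mathcal A$. Therefore
\[
\frac12\frac d{dt}\norm{Z\theta}_{L^2}^2\le(\dot\rho+C\mathcal A\rho)\norm{\JB\nabla^{s_0/2}Z\theta}_{L^2}^2+C\mathcal A\big(1+\norm{Z\theta}_{L^2}^2\big).
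\]
Let $\mathcal A_0=2+\sup_t\norm\theta_{H^3}$ and $\rho(t)=\rho(1)e^{-2C\mathcal A_0(t-1)}$. If $\rho(1)$ is small, a continuity argument shows that $\rho\norm{Z\theta}_{L^2}\le1$ throughout the interval. To justify the computation, replace $\JB p^{s_0}$ by $\min(\JB p,\Lambda)^{s_0}$ and let $\Lambda\to\infty$. Continuity in time, with a smaller radius, follows from the equation.

The claims on $f$ hold because composition with an analytic diffeomorphism is bounded on compactly supported Gevrey functions, after decreasing the radius. For $E(1)$ we use $V(1,\cdot)=b$ and $s<s_0$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BM} J. Bedrossian and N. Masmoudi, \emph{Inviscid damping and the asymptotic stability of planar shear flows in the 2D Euler equations}, Publ. Math. IH\'ES 122 (2015).
\bibitem{CCG} A. Castro, D. C\'ordoba and J. G\'omez-Serrano, \emph{Global smooth solutions for the inviscid SQG equation}, Mem. Amer. Math. Soc. 266 (2020).
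\bibitem{CFMS} A. Castro, D. Faraco, F. Mengual and M. Solera, \emph{Unstable vortices, sharp non-uniqueness with forcing, and global smooth solutions for the SQG equation}, arXiv:2502.10274.
\bibitem{CCCGW} D. Chae, P. Constantin, D. C\'ordoba, F. Gancedo and J. Wu, \emph{Generalized surface quasi-geostrophic equations with singular velocities}, Comm. Pure Appl. Math. 65 (2012).
\bibitem{CGI} D. C\'ordoba, J. G\'omez-Serrano and A. D. Ionescu, \emph{Global solutions for the generalized SQG patch equation}, Arch. Ration. Mech. Anal. 233 (2019).
\bibitem{GIP} J. G\'omez-Serrano, A. D. Ionescu and J. Park, \emph{Quasiperiodic solutions of the generalized SQG equation}, arXiv:2303.03992.
\bibitem{GS} P. Gravejat and D. Smets, \emph{Smooth travelling-wave solutions to the inviscid surface quasi-geostrophic equation}, Int. Math. Res. Not. (2019).
\bibitem{HHM} Z. Hassainia, T. Hmidi and N. Masmoudi, \emph{KAM theory for active scalar equations}, arXiv:2110.08615.
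\bibitem{HIZ} S. He, S. Iyer and W. Zhao, \emph{Nonlinear inviscid damping of Couette flow with vorticity perturbations supported up to the boundary}, arXiv:2610.29975.
\bibitem{IJ1} A. D. Ionescu and H. Jia, \emph{Inviscid damping near the Couette flow in a channel}, Comm. Math. Phys. 374 (2020).
\bibitem{IJ2} A. D. Ionescu and H. Jia, \emph{Non-linear inviscid damping near monotonic shear flows}, Acta Math. 230 (2023).
\bibitem{IJ3} A. D. Ionescu and H. Jia, \emph{On the nonlinear stability of shear flows and vortices}, Proceedings of the International Congress of Mathematicians 2022.
\bibitem{LO} C. D. Levermore and M. Oliver, \emph{Analyticity of solutions for a generalized Euler equation}, J. Differential Equations 133 (1997).
\bibitem{LMZ} H. Li, N. Masmoudi and W. Zhao, \emph{Asymptotic stability of two-dimensional Couette flow in a viscous fluid}, arXiv:2208.14898.
\bibitem{MB} A. J. Majda and A. L. Bertozzi, \emph{Vorticity and Incompressible Flow}, Cambridge University Press, 2002.
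\bibitem{MSZ} N. Masmoudi, B. Said-Houari and W. Zhao, \emph{Stability of Couette flow for 2D Boussinesq system without thermal diffusivity}, arXiv:2010.01612.
\bibitem{MZ} N. Masmoudi and W. Zhao, \emph{Nonlinear inviscid damping for a class of monotone shear flows in a finite channel}, Ann. of Math. 199 (2024).
\bibitem{R} S. Resnick, \emph{Dynamical problems in non-linear advective partial differential equations}, Ph.D. thesis, University of Chicago, 1995.
\bibitem{SZZ} D. Sinambela, W. Zhao and R. Zi, \emph{Asymptotic stability of the two-dimensional Couette flow for the Stokes-transport equation in a finite channel}, arXiv:2405.12166.
\bibitem{SZZ3} D. Sinambela, W. Zhao and R. Zi, \emph{Asymptotic stability of the three-dimensional Couette flow for the Stokes-transport equation}, arXiv:2405.12173.
\bibitem{Z} A. Zlato\v s, \emph{Local regularity and finite time singularity for the generalized SQG equation on the half-plane}, Duke Math. J. (2025).
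\end{thebibliography}
\end{document}
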